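\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{(\Alph{assumption})}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hs}{\mathrm{hs}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\Bes}{\mathrm{Bessel}_\beta}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
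\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}

\title[Universality for arbitrary block variance profiles]{Universality for Random Matrices with Arbitrary Block Variance Profile:\\ the Bulk and the Singular Origin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 15B52}
\keywords{Wigner-type matrices, Universality, Spectral singularity, Meijer $G$-kernel, Local law}

\begin{document}

\begin{abstract}
We consider real symmetric and complex Hermitian matrices with independent entries whose variances are constant on blocks of size $N$ and may vanish on any set of blocks. The density of states can then diverge at the origin, where the sine, Airy and Pearcey statistics do not apply. We determine the local statistics there for every profile that does not force a kernel. On the scale $N^{-1-\ell/2}$, where $\ell$ is the length of the longest path in a graph read off from the profile, the eigenvalues converge to the reciprocal spectrum of an explicit random Hilbert--Schmidt operator. The limit depends on the entry distribution only through the symmetry class. This yields an infinite family of universality classes, which includes the hard edge limits of products of Ginibre matrices, and the limit law of the smallest singular value for every such block pattern. At all other energies of positive density we prove fixed energy sine universality for irreducible profiles. The proof does not use Dyson Brownian motion. It rests on a random walk on a compact group that is generated by adding rows to the matrix.
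\end{abstract}
\maketitle

\section{Introduction}

The Wigner--Dyson--Mehta (WDM) conjecture predicts that the eigenvalues of a large Hermitian random matrix, viewed on the scale of their spacing, forget the distribution of the entries. For \emph{Wigner-type} matrices, whose entries are independent but have different variances, three kinds of local statistics have been established. The sine kernel appears in the bulk \cite{AEK17} and the Airy kernel at regular edges \cite{AEKS}. The Pearcey kernel appears at cusps, as was proved by Erd\H{o}s, Kr\"uger and Schr\"oder \cite{EKS}. Cusp universality was then extended to real symmetric matrices \cite{CEKS} and to correlated entries \cite{EHR}. By the classification of singularities in \cite{AEK20} this list is exhaustive under two hypotheses. The first is \emph{fullness}: all variances are comparable. The second is \emph{boundedness} of the solution to the Dyson equation.

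Both hypotheses fail in very simple examples. If $W$ is a Wigner matrix and $X$ is a square matrix with independent entries, then the density of states of
\begin{equation}\label{ex}
H=\begin{pmatrix}W&X\\X^*&0\end{pmatrix}
\end{equation}
diverges like $|E|^{-1/3}$ at $E=0$. Kr\"uger and Renfrew \cite{KR} found the order of this divergence for every pattern of vanishing blocks that does not force a kernel; see also \cite{Kol}. It is $|E|^{-\ell/(\ell+2)}$, where $\ell$ is an integer determined by the pattern. The local statistics at these points must differ from the three known types. To our knowledge the only result about them concerns the one-point function of Gaussian matrices with two or three blocks \cite{EK}. For general patterns neither a limit nor its universality was known.

The main result of this paper, Theorem \ref{thm origin}, settles both questions for all these profiles and both symmetry classes. The profile defines a directed acyclic graph. Each vertex carries a sine or a Bessel process, and each arrow carries an infinite Gaussian matrix. Multiplying these objects along the longest paths and summing gives a compact operator $T$, and the rescaled eigenvalues of $H$ converge to the reciprocals of the eigenvalues of $T$. In Theorem \ref{thm bulk} we also show that sine statistics hold at every other energy of positive density. The two theorems together describe the local statistics of these matrices wherever the density does not vanish, with no fullness and no boundedness assumption.

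The three step strategy used in \cite{AEK17,AEKS,EKS} adds a small Gaussian matrix to all entries. This is not possible here, since filling the zero blocks destroys the singularity. We instead expand $H^{-1}$ along the graph. The expansion reduces the problem to the indecomposable parts of the profile, which still have zero blocks. For each of them we need the local statistics exactly at energy zero, the equidistribution of the corresponding eigenvectors among the blocks, and control of the conditionally convergent trace of the inverse. For the last purpose we prove a local law without any $N^\epsilon$ loss.

The main new ingredient is a short proof of sine universality. We test the resolvent at a microscopic spectral parameter against $r$ random vectors and take the Cayley transform of the resulting $r\times r$ matrix. This gives a unitary matrix $U$ whose law is invariant under conjugation. Adding one row and column to $H$ acts on $U$ as $U\mapsto DUD$, with a fixed diagonal phase matrix $D$. Conjugations and this map generate a random walk on a compact group, so $U$ is uniformly distributed apart from its determinant. The determinant is forgotten as $r\to\infty$, and the law of $U$ determines the local statistics.

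Several ideas have earlier sources. The law of $U$ is the Poisson kernel of scattering theory \cite{Bro}, and its scalar case is the Cauchy law studied in \cite{AW}. The recovery of a point process from corners of an invariant matrix goes back to \cite{OV,BO}, and the independence in Lemma \ref{lem det} to \cite{Ner}. At the hard edge we use the sampling argument of Tao and Vu \cite{TV}. Local laws without logarithmic losses were obtained for Wigner matrices in \cite{CMS}, and fluctuation averaging is explained in \cite{EKYY}. For primitive profiles, eigenvector equidistribution with the optimal rate is due to Erd\H{o}s and Riabov \cite{ER}. We expect that in that case Theorem \ref{thm bulk} could also be derived from their result by the methods of \cite{LSY,XYYY} or \cite{BH}. The proofs below do not use these works.

We do not treat edges and cusps of profiles with zero blocks, nor the origin when the profile forces a kernel. We prove no rate of convergence.

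\medskip
\noindent\textbf{Notations.} We write $f\lesssim g$ if $f\le Cg$, where $C$ may depend on the profile, the energy, the constants in Assumption \ref{A} and the fixed parameters in the statement at hand. The scalar product $\langle\cdot,\cdot\rangle$ and the Hilbert--Schmidt norm $\|\cdot\|_\hs$ are not normalised, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable. Products and quotients of vectors are taken entrywise. A vector in $\C^K$ is identified with the diagonal matrix that is constant on each block, and $P_a$ is the projection onto block $a$. Convergence of point processes means convergence in distribution for the vague topology.

\section{Main results}

\subsection{The Dyson equation}
Fix $K\in\mathbb N$ and a symmetric $K\times K$ matrix $S=(s_{ab})$ with non-negative entries, the \emph{profile}. Let $H=(h_{ij})$ be a $KN\times KN$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix whose entries on and above the diagonal are independent and centred. The indices are split into $K$ blocks of size $N$, and $a(i)$ denotes the block of $i$.

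\begin{assumption}[Bounded moments]\label{A}
For every $p\in\mathbb N$ we have $\E|h_{ij}|^p\le C_pN^{-p/2}$.
\end{assumption}
\begin{assumption}[Block profile]\label{B}
For $i\ne j$ we have $\E|h_{ij}|^2=s_{a(i)a(j)}/N$, and $\E h_{ij}^2=0$ if $\beta=2$. If $s_{aa}=0$, then the diagonal entries in block $a$ vanish.
\end{assumption}

The entries need not be identically distributed. For $\Im z>0$ the \emph{Dyson equation}
\begin{equation}\label{dyson}
-\frac1{m_a(z)}=z+(Sm(z))_a,\qquad a=1,\dots,K,
\end{equation}
has a unique solution with $\Im m_a>0$, and each $m_a$ is the Stieltjes transform of a probability measure \cite{AEK19}. We set $\rho(z):=(\pi K)^{-1}\sum_a\Im m_a(z)$, and we denote the eigenvalues of $H$ by $\lambda_\alpha$.

We use two classical point processes \cite{For}. Let $\Sine$ be the limit of the points $N\lambda_\alpha$ for an $N\times N$ GOE or GUE matrix with off-diagonal variance $1/N$. It is stationary with intensity $1/\pi$, and the number of its points in an interval of length $t$ has variance $O(\log(2+t))$. Let $\Bes$ be the limit of $N$ times the singular values of an $N\times N$ matrix with independent real or complex Gaussian entries of variance $1/N$.

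\subsection{Bulk universality}
A reducible profile gives a direct sum of independent matrices, so here we assume irreducibility.

\begin{theorem}[Bulk universality]\label{thm bulk}
Let $S$ be irreducible and let $E\neq0$ satisfy $\limsup_{\eta\downarrow0}\rho(E+\ii\eta)>0$. Then $m(E):=\lim_{\eta\downarrow0}m(E+\ii\eta)$ exists. With $Z:=\sum_a\Im m_a(E)$, the points $NZ(\lambda_\alpha-E)$ converge to $\Sine$.
\end{theorem}

\subsection{Universality at the origin}\label{sec graph}
A \emph{positive diagonal} of $S$ is a set of positive entries $(s_{a\pi(a)})_{a=1}^K$ for a permutation $\pi$. If there is none, then by the Frobenius--K\"onig theorem $H$ has a kernel of dimension at least $N$. We assume from now on, when working at the origin, that there is one. Write
\[
S=S_0+S_1,
\]
where $S_0$ keeps the entries that lie on some positive diagonal. A square non-negative matrix is \emph{fully indecomposable} if it has a positive diagonal, all its positive entries lie on one, and its bipartite graph is connected. Such a matrix is primitive.

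The Frobenius normal form \cite[Chapter 4]{BR} is unique, so it respects the symmetry of $S$. It provides a partition $\mathcal V$ of $\{1,\dots,K\}$ and an involution $I\mapsto I^*$ of $\mathcal V$ with the following properties. The matrix $S_0$ consists of the submatrices $S[I^*,I]$, and each of them is fully indecomposable. The directed graph on $\mathcal V$ with
\[
I\to J\quad\Longleftrightarrow\quad S_1[I^*,J]\ne0
\]
is acyclic. Let $\ell\ge0$ be the number of arrows in its longest path.

By the Sinkhorn--Knopp theorem \cite{SK} there is a unique positive vector $x\in\R^K$ with
\begin{equation}\label{sinkhorn}
x_a(S_0x)_a=1\quad\text{for all }a,\qquad Z_I:=\sum_{a\in I}x_a=\sum_{a\in I^*}x_a\quad\text{for all }I.
\end{equation}
We define the symmetric weights
\[
w_{IJ}:=\sum_{a\in I,\,b\in J}x_a(S_1)_{ab}\,x_b .
\]

\begin{definition}[Limit operator]\label{def T}
For each set $\{I,I^*\}$ take an independent point process $\tau^I=\tau^{I^*}=(\tau^I_\alpha)_\alpha$. Its law is $\Sine$ if $I=I^*$ and $\Bes$ otherwise. Let $\mathfrak h=\bigoplus_I\mathfrak h_I$, where $\mathfrak h_I$ has an orthonormal basis $(e^I_\alpha)_\alpha$ indexed by the points of $\tau^I$. Set
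\[
\bZ e^I_\alpha:=Z_Ie^I_\alpha,\qquad \bD_Le^I_\alpha:=\frac{\mathbf 1(|\tau^I_\alpha|\le L)}{\tau^I_\alpha}\,e^{I^*}_\alpha .
\]
Let $\bG$ be an independent infinite Hermitian array of centred Gaussians, real if $\beta=1$ and complex if $\beta=2$. Its entries are independent up to symmetry, and those between $\mathfrak h_I$ and $\mathfrak h_J$ have variance $w_{IJ}$. The diagonal blocks are GOE or GUE with off-diagonal variance $w_{II}$. Finally put
\[
T_L:=\bZ^{1/2}\,\bD_L(\bG\bD_L)^\ell\,\bZ^{1/2}.
\]
\end{definition}

Only the longest paths of the graph contribute to the finite rank operator $T_L$.

\begin{theorem}[Universality at the origin]\label{thm origin}
Let $S$ have a positive diagonal. As $L\to\infty$, the operators $T_L$ converge in probability, in Hilbert--Schmidt norm, to a self-adjoint operator $T$ that almost surely has infinite rank. For every $H$ satisfying Assumptions \ref{A}--\ref{B},
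\[
\sum_\alpha\delta_{N^{1+\ell/2}\lambda_\alpha}\;\longrightarrow\;\sum_{t\in\Spec T\setminus\{0\}}\delta_{1/t},
\]
where eigenvalues are counted with multiplicity.
\end{theorem}

\begin{example}
Let $D$ and $D'$ be the diagonal matrices of reciprocals of independent $\Bes$ and $\Sine$ processes. For \eqref{ex} we have $\ell=1$ and $T=DWD$, where $W$ is now an infinite GOE or GUE matrix. For
\[
S=\begin{pmatrix}0&1&1\\1&1&0\\1&0&0\end{pmatrix}
\]
we have $\ell=2$ and $T=DXD'X^*D$, where $X$ has independent standard Gaussian entries.
\end{example}

The theorem applies to a non-Hermitian block matrix $X$ with independent entries through its Hermitization $H=\left(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\right)$. The graph then consists of two mirror copies.

\begin{corollary}[Small singular values]\label{cor}
Suppose that the Hermitization of $X$ satisfies the assumptions of Theorem \ref{thm origin}, and let $\sigma_1\le\sigma_2\le\dots$ be the singular values of $X$. Then $N^{1+\ell/2}\sigma_1$ converges in distribution to $\|T\|^{-1}\in(0,\infty)$.

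Suppose in addition that the longest path $I_0\to\dots\to I_\ell$ is unique up to its mirror image, and put $c:=Z_{I_0}Z_{I_\ell}\prod_{j=1}^\ell w_{I_{j-1}^*I_j}$. Then the points $cN^{\ell+2}\sigma_\alpha^2$ converge to the hard edge limit of a product of $\ell+1$ independent square Ginibre matrices. For $\beta=2$ this is the determinantal process of \cite{KZ} with the Meijer $G$-kernel
\[
\int_0^1G^{1,0}_{0,\ell+2}\Bigl(\begin{matrix}-\\0,\dots,0\end{matrix}\Big|\,ux\Bigr)\,G^{\ell+1,0}_{0,\ell+2}\Bigl(\begin{matrix}-\\0,\dots,0\end{matrix}\Big|\,uy\Bigr)\,\mathrm du .
\]
\end{corollary}

Block upper triangular matrices realise every value of $\ell$.

\subsection{Local law}
The building blocks of both theorems are the following pairs.

\begin{definition}\label{def reg}
The pair $(S,E)$ is \emph{regular} in each of these cases:
\begin{enumerate}
\item[(i)] $S$ and $E$ are as in Theorem \ref{thm bulk};
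\item[(ii)] $E=0$ and $S$ is fully indecomposable;
\item[(iii)] $E=0$ and $S=\left(\begin{smallmatrix}0&S'\\S'^t&0\end{smallmatrix}\right)$ with $S'$ fully indecomposable.
\end{enumerate}
Case (iii) is called \emph{chiral}. In this case $\varepsilon\in\{\pm1\}^K$ indicates the two sides. Otherwise we set $\varepsilon:=0$.
\end{definition}

Put $G(z):=(H-z)^{-1}$ and $g_a(z):=N^{-1}\Tr P_aG(z)$. The next two results hold for regular pairs. They hold uniformly for all matrices obtained from $H$ by deleting a bounded number of indices.

\begin{theorem}[Local law]\label{thm ll}
Let $z=E+\ii\eta$ with $1/N\le\eta\le1$, and put $\Lambda:=N\eta$. For every $p$,
\[
\|G_{ii}\|_p+\|1/G_{ii}\|_p\lesssim1,\qquad\|G_{ij}-\delta_{ij}m_{a(i)}\|_p\lesssim\Lambda^{-1/2},\qquad\|g_a-m_a\|_2\lesssim\Lambda^{-1}.
\]
\end{theorem}

\begin{theorem}[Equidistribution]\label{thm que}
Let $\Pi_L$ be the spectral projection of $H$ onto $[E-L/N,E+L/N]$. If $f\in\R^K$ satisfies $\langle f,\Im m(E)\rangle=\langle\varepsilon f,\Im m(E)\rangle=0$, then $\E\|\Pi_Lf\Pi_L\|_\hs^2\to0$ for every fixed $L$.
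\end{theorem}

\section{Local law}
Throughout this section $(S,E)$ is regular.

\subsection{Stability}

\begin{lemma}\label{lem stab}
The limit $m(E)$ exists and has positive imaginary part. If $E=0$, then $m(0)=\ii x$ with $x$ from \eqref{sinkhorn}. The kernel of $1-|m(E)|^2S$ is spanned by $\Im m(E)$, and $1-m(E)^2S$ is invertible unless the pair is chiral. Moreover, there is $\delta>0$ such that for all $z=E+\ii\eta$ with $\eta>0$ and all $g\in\C^K$ with $|g-m(z)|\le2\delta$,
\begin{equation}\label{stab}
\min_a|z+(Sg)_a|\ge\delta,\qquad|g-m(z)|\lesssim\Bigl|g+\frac1{z+Sg}\Bigr|+|\langle\varepsilon,g\rangle| .
\end{equation}
\end{lemma}

\begin{proof}
Multiplying \eqref{dyson} by $\varepsilon_am_a$ and summing gives $\langle\varepsilon,m\rangle=0$.

Let first $E=0$. By uniqueness $m(-\bar z)=-\overline{m(z)}$, so $m(\ii\eta)=\ii v$ with $v>0$ and $v(\eta+Sv)=1$. Hence $v$ minimises
\[
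J_\eta(v):=\tfrac12\langle v,Sv\rangle+\eta\sum_av_a-\sum_a\log v_a,
\]
which is convex in $\log v$. By the Sinkhorn--Knopp theorem, $x$ is the only minimiser of $J_0$ up to the scaling $v\mapsto e^{t\varepsilon}v$. This scaling preserves $J_0$ and is fixed by $\langle\varepsilon,v\rangle=0$. Since $J_0(v)\le J_\eta(v)\le J_\eta(x)=J_0(x)+O(\eta)$, convexity implies $v\to x$.

Next let $m$ be a solution of \eqref{dyson} with $\Im m>0$ at some $z=E+\ii\eta$, $\eta\ge0$, and let $\varphi_a:=\arg m_a\in(0,\pi)$. We have $\Im m=|m|^2(\eta+S\Im m)$. Thus the irreducible matrix
\[
\mathsf P_{ab}:=|m_a|^2s_{ab}\,\frac{\Im m_b}{\Im m_a}
\]
has row sums less than one if $\eta>0$, and equal to one if $\eta=0$. The matrices $|m|^2S$ and $m^2S$ are conjugate to $\mathsf P$ and $e^{2\ii\varphi}\mathsf P$. This identifies the kernel of $1-|m|^2S$ at $\eta=0$ and shows that $1-m^2S$ is invertible for $\eta>0$.

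Suppose that $\eta=0$ and $e^{2\ii\varphi}\mathsf Pu=u\ne0$. By the maximum principle $|u_a|$ is constant and $u_b=e^{-2\ii\varphi_a}u_a$ whenever $s_{ab}>0$. Exchanging $a$ and $b$ gives $\varphi_b=\pi-\varphi_a$. Then $-1/m_a$ and $(Sm)_a$ have the same non-real direction, so their difference $E$ vanishes. For $m=\ii x$ we get $u_b=-u_a$, so $S$ is bipartite. This happens only in the chiral case. There the kernel of $1-m^2S$ is spanned by $\varepsilon x$, which is not orthogonal to $\varepsilon$.

Now let $E\neq0$. The symmetric matrix $|m|S|m|$ is conjugate to $\mathsf P$, so its norm is at most one. From $zm=-1-m\,Sm$ we see that $m$ stays bounded as $\eta\downarrow0$. Some limit point solves \eqref{dyson} at $E$ and has non-zero imaginary part. By irreducibility its imaginary part is positive. As $1-m^2S$ is invertible at this point, the implicit function theorem extends it to a solution near $E$. This solution is $m(z)$ by uniqueness.

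In all cases the map $u\mapsto((1-m^2S)u,\langle\varepsilon,u\rangle)$ is injective and continuous in $\eta\in[0,\infty]$. Its first component is the derivative of $g+1/(z+Sg)$ at $g=m$. Compactness gives \eqref{stab}.
\end{proof}

\subsection{Bootstrapping}
Let $G^{(i)}$ be the resolvent of $H$ with index $i$ deleted, and use the same superscript for derived quantities. Let $\bh$ be the $i$-th column of $H$ without its $i$-th entry, and let $\E_i$ be the expectation over the $i$-th row and column. We use the Ward identity $GG^*=\Im G/\eta$ and the standard moment bound \cite[Lemma B.26]{BS}
\begin{equation}\label{quad}
\E_i|\bh^*A\bh-\E_i\bh^*A\bh|^p\lesssim(\|A\|_\hs/N)^p
\end{equation}
for $A$ independent of the $i$-th row.

\begin{proof}[Proof of Theorem \ref{thm ll}]
The Schur complement formula reads
\begin{equation}\label{schur}
\frac1{G_{ii}}=-z-(Sg)_{a(i)}+\Upsilon_i,\qquad\Upsilon_i:=h_{ii}-(1-\E_i)\bh^*G^{(i)}\bh+\bigl(S(g-g^{(i)})\bigr)_{a(i)} .
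\end{equation}
We have $\Tr P_a(G-G^{(i)})=(GP_aG)_{ii}/G_{ii}$, so $|g-g^{(i)}|\lesssim1/\Lambda$. By \eqref{quad},
\begin{equation}\label{ups}
\E_i|\Upsilon_i|^p\lesssim\Lambda^{-p/2}(1+|g^{(i)}|)^{p/2}
\end{equation}
for $1/N\le\eta\lesssim1$. In the chiral case $\Tr\varepsilon G=-(\Tr\varepsilon)/z$, so $|\langle\varepsilon,g\rangle|\lesssim1/\Lambda$. The Ward identity also gives
\begin{equation}\label{harnack}
|\partial_z\log G_{ii}|\le1/\Im z,
\end{equation}
and the same bound holds for $g_a$ and $m_a$.

Choose $\theta<1$ close to one and scales $\eta_k=\theta^k\eta_0$ that contain the given $\eta$. Here $\eta_0\sim1$ is so large that $|g-m|\le\delta$ holds surely at $\eta_0$. We only consider $\eta_k\ge1/N$. Let $\Omega_k$ be the event that $|g-m|\le\delta$ at $\eta_0,\dots,\eta_k$. By \eqref{harnack}, on $\Omega_{k-1}$ we have $|g-m|\le2\delta$ at $\eta_k$. Hence \eqref{ups} gives
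\[
\|\mathbf 1_{\Omega_{k-1}}\Upsilon_i(\eta_j)\|_p\lesssim(N\eta_j)^{-1/2},\qquad j\le k .
\]
If $\Omega_{k-1}$ holds and $|\Upsilon_i(\eta_{k-n})|\le\delta/2$, then $|G_{ii}(\eta_{k-n})|\le2/\delta$ by \eqref{stab} and \eqref{schur}. It follows from \eqref{harnack} that $|G_{ii}(\eta_k)|\le2\theta^{-n}/\delta$. On $\Omega_{k-1}$ this bound therefore fails with probability $O(\theta^{np/2})$ for every $p$, and for $n\ge k$ it never fails. So $\mathbf 1_{\Omega_{k-1}}G_{ii}(\eta_k)$ has bounded moments. The same is true for $\mathbf 1_{\Omega_{k-1}}/G_{ii}(\eta_k)$ by \eqref{schur}.

We rewrite \eqref{schur} as
\begin{equation}\label{resid}
G_{ii}+\frac1{z+(Sg)_{a(i)}}=\frac{G_{ii}\Upsilon_i}{z+(Sg)_{a(i)}} .
\end{equation}
Averaging over each block and using \eqref{stab} gives $\|\mathbf 1_{\Omega_{k-1}}(g-m)(\eta_k)\|_p\lesssim(N\eta_k)^{-1/2}$. By Markov's inequality and summation,
\[
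\P(\Omega_{k-1}\setminus\Omega_k)\le\P(\Omega_k^c)\lesssim(N\eta_k)^{-p}\qquad\text{for every }p .
\]
On $\Omega_{j-1}\setminus\Omega_j$ with $j\le k$ we bound $|G_{ii}(\eta_k)|^{\pm1}$ by $(\eta_j/\eta_k)|G_{ii}(\eta_j)|^{\pm1}$. The probability of this event compensates any power of $\eta_j/\eta_k$. This proves the first claim.

Now \eqref{ups} gives $\|\Upsilon_i\|_p\lesssim\Lambda^{-1/2}$, and $\|g-m\|_p\lesssim\Lambda^{-1/2}$ holds without the indicator. The bound on $G_{ii}-m_{a(i)}$ follows from \eqref{schur}. For $j\ne i$ we have $G_{ij}=-G_{ii}(\bh^*G^{(i)})_j$ and $\E_i|(\bh^*G^{(i)})_j|^p\lesssim(\Im G^{(i)}_{jj}/\Lambda)^{p/2}$. This proves the second claim.

For the third claim put $\Xi_i:=(1-\E_i)(1/G_{ii})$, so that $\Upsilon_i=\Xi_i+O(1/\Lambda)$. On $\Omega_k$ the right side of \eqref{resid} equals $-m_{a(i)}^2\Xi_i$ up to an error $O(1/\Lambda)$ in $L^2$. For $i\neq j$ the projections $\E_i$ and $\E_j$ commute, so
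\[
\E\,\Xi_i\overline{\Xi_j}=\E\bigl[(1-\E_j)\Xi_i\;\overline{(1-\E_i)\Xi_j}\,\bigr].
\]
Inside $(1-\E_j)\Xi_i$ we may replace $1/G_{ii}$ by
\[
\frac1{G_{ii}}-\frac1{G_{ii}^{(j)}}=-\frac{G_{ij}G_{ji}}{G_{ii}G_{jj}G^{(j)}_{ii}},
\]
which is $O(1/\Lambda)$ in $L^2$. Hence the block averages of $\Xi_i$ are $O(1/\Lambda)$ in $L^2$, and \eqref{stab} finishes the proof.
\end{proof}

We record two consequences. Let $u_\alpha$ be the normalised eigenvectors and let $L\ge1$ be fixed. Comparing with $\Im G_{ii}(E+\ii/N)$ and with $\Im g(E+\ii L/N)$ gives
\begin{equation}\label{deloc}
\|N(\Pi_L)_{ii}\|_p\le C_{p,L},\qquad\E\sum_{|\lambda_\alpha-E|>L/N}\frac1{N^2|\lambda_\alpha-E|^2}\le\frac CL,
\end{equation}
where $C$ does not depend on $L$. By \eqref{harnack}, the moments of $G_{ii}(E+\zeta/N)$ are bounded for each fixed $\zeta$ with $\Im\zeta>0$.

\subsection{Equidistribution of eigenvectors}

\begin{proof}[Proof of Theorem \ref{thm que}]
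Take $z=E+\ii\Lambda/N$. In this proof $o(1)$ refers to the limit $N\to\infty$ followed by $\Lambda\to\infty$, so we may replace $m(z)$ by $m=m(E)$. Let $G^\sharp$ stand for $G$ or $G^*$, and let $m^\sharp$ be $m$ or $\bar m$ accordingly. Define
\[
t^\sharp_a:=\frac\eta N\Tr P_aGfG^\sharp,\qquad\Phi:=\frac{\eta^3}N\|GfG^\sharp\|_\hs^2=\frac\eta N\Tr(f\,\Im G\,f\,\Im G).
\]
We write $t$ and $t^*$ for the two choices. These quantities have bounded moments, and
\begin{equation}\label{phi}
\Phi=\tfrac12\Re\langle f,t^*-t\rangle,\qquad\|\Pi_Lf\Pi_L\|_\hs^2\le4\Lambda\Phi\quad\text{for }\Lambda\ge L .
\end{equation}
It therefore suffices to show that $\E\Phi=o(1/\Lambda)$.

In the chiral case $\varepsilon G\varepsilon=-G^*$, so $t$ equals $-\varepsilon$ times the vector $t^*$ formed with $\varepsilon f$ in place of $f$. Since $\varepsilon f$ satisfies the same hypotheses as $f$, in that case we only need to study $t^*$.

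Fix $i$ in block $a$. Write $G':=G^{(i)}$, extended by zero, and let $t'^\sharp$ and $\Phi'$ be formed with $G'$. Then
\[
G=G'+G_{ii}(e_i-G'\bh)(e_i^*-\bh^*G'),
\]
and the same identity holds for $G^*$. In particular
\begin{equation}\label{row}
\eta(GfG^\sharp)_{ii}=G_{ii}G^\sharp_{ii}(\eta f_a+y_i),\qquad y_i:=\eta\,\bh^*G'fG'^\sharp\bh=(St'^\sharp)_a+W_i .
\end{equation}
Here $\E_iW_i=0$, and $\E_i|W_i|^p\lesssim(\Phi'/\Lambda)^{p/2}$ by \eqref{quad}.

We next insert the rank one identity into $t^\sharp$. The vectors $e_i-G'\bh$ and $e_i^*-\bh^*G'$ have norm $O(\eta^{-1/2})$ in every $L^p$. The vectors $G'fG'^\sharp\bh$ and $\bh^*G'fG'^\sharp$ have conditional mean square $O(\Phi'/\eta^3)$. The two terms that are linear in the rank one matrix contain one vector of each kind. The quadratic term contains $f_a+y_i/\eta$ and two vectors of the first kind. Thus
\begin{equation}\label{minor}
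\|t^\sharp-t'^\sharp\|_1\lesssim\Lambda^{-1}\bigl((\E\Phi')^{1/2}+\|y_i\|_2+\eta\bigr).
\end{equation}

\emph{Rough bound.} Average \eqref{row} over block $a$. By Theorem \ref{thm ll} and \eqref{minor},
\[
(1-mm^\sharp S)\,t^\sharp=o(1)\qquad\text{in }L^1 .
\]
Moreover, $\sum_at^*_a=\langle f,\Im g\rangle=o(1)$. Lemma \ref{lem stab} now gives $t^\sharp=o(1)$, and then $\Phi=o(1)$ by \eqref{phi}. These bounds hold in every $L^p$, since all moments are bounded. They apply to $G'$ as well, so $y_i=o(1)$. Consequently the right side of \eqref{minor} is $o(1/\Lambda)$.

\emph{Improved bound.} We have
\[
\frac1{G_{ii}}-\frac1{m_a(z)}=\Xi_i-\bigl(S(g^{(i)}-m(z))\bigr)_a,\qquad\E_i\Xi_i=0 .
\]
Expand $G_{ii}$ to second order in this difference and use all three bounds of Theorem \ref{thm ll}. This gives $\|\E_i[G_{ii}G_{ii}^\sharp]-m_a(z)m_a(z)^\sharp\|_2\lesssim1/\Lambda$. Hence, up to terms that vanish as $N\to\infty$,
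\[
\bigl|\E\,G_{ii}G_{ii}^\sharp\,y_i-m_am_a^\sharp\,\E(St'^\sharp)_a\bigr|\lesssim\Lambda^{-1}\|t'^\sharp\|_2+\Lambda^{-1/2}\|W_i\|_2=o(1/\Lambda).
\]
Together with \eqref{row} and \eqref{minor} we obtain $(1-mm^\sharp S)\,\E t^\sharp=o(1/\Lambda)$. By Lemma \ref{lem stab}, $\E t^*$ is within $o(1/\Lambda)$ of a multiple of $\Im m$, which is orthogonal to $f$. In the non-chiral case also $\E t=o(1/\Lambda)$. Now \eqref{phi} gives $\E\Phi=o(1/\Lambda)$.
\end{proof}

\section{Universality for regular pairs}
In Sections \ref{sec resp}--\ref{sec walk} the pair $(S,E)$ is regular and not chiral. We write $m=m(E)$, $Z=\sum_a\Im m_a$ and $\tau_\alpha:=NZ(\lambda_\alpha-E)$, and we evaluate $G$ at $z=E+\zeta/(NZ)$. We prove the following statement, which contains Theorem \ref{thm bulk}.

\begin{proposition}\label{prop sine}
The points $\tau_\alpha$ converge to $\Sine$.
\end{proposition}

\subsubsection*{Proof strategy.} We first compute the response of $G$ to random test vectors in terms of a subsequential limit of the $\tau_\alpha$. A new row of $H$ is such a test vector. A coordinate vector turns out to give the same response. The Schur complement formula then becomes a symmetry, and this symmetry determines the limit.

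\subsection{Response to random vectors}\label{sec resp}
Theorem \ref{thm que} with $f=P_a-\Im m_a/Z$ shows that, uniformly over $|\tau_\alpha|,|\tau_{\alpha'}|\le L$,
\begin{equation}\label{que}
\langle u_\alpha,P_au_{\alpha'}\rangle=\delta_{\alpha\alpha'}\,\Im m_a/Z+o(1)\qquad\text{in probability}.
\end{equation}
Consider the Herglotz function
\[
\gamma_N(\zeta):=\frac1Z\sum_a(g_a-\Re m_a)=\sum_\alpha\frac1{\tau_\alpha-\zeta}-\frac1Z\sum_a\Re m_a .
\]
By Theorem \ref{thm ll} these functions are tight. Any subsequential limit $\gamma$ satisfies $\gamma(\ii\Lambda)\to\ii$ in probability as $\Lambda\to\infty$. Along the same subsequence the points $\tau_\alpha$ converge to the poles of $\gamma$, counted with multiplicity, and we keep their name. The behaviour at infinity shows that there are infinitely many poles and that $\gamma$ has no linear term. Hence $\Im\gamma(\zeta)=\sum_\alpha\Im\zeta/|\tau_\alpha-\zeta|^2$.

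For the same $f$, the difference $\langle f,g(\zeta)-g(\ii\Lambda)\rangle$ is a sum over $\alpha$ whose terms are $\langle u_\alpha,fu_\alpha\rangle\,O(\tau_\alpha^{-2})$ for large $\tau_\alpha$. It tends to zero by \eqref{deloc} and \eqref{que}. Since $g(\ii\Lambda)-m$ is small for large $\Lambda$, we get
\begin{equation}\label{trace}
g_a(\zeta)=\Re m_a+\gamma_N(\zeta)\Im m_a+o(1)\qquad\text{in probability}.
\end{equation}

Given a limit $\gamma$, let $\xi_\alpha$ be independent standard Gaussian vectors in $\R^r$ if $\beta=1$, or in $\C^r$ if $\beta=2$. Define the $r\times r$ matrix
\begin{equation}\label{Gamma}
\Gamma_r(\zeta):=\gamma(\zeta)+\sum_\alpha\frac{\xi_\alpha\xi_\alpha^*-1}{\tau_\alpha-\zeta}.
\end{equation}
The series converges almost surely to a meromorphic function that is Hermitian on the real line. Its imaginary part is $\sum_\alpha\xi_\alpha\xi_\alpha^*\Im\zeta/|\tau_\alpha-\zeta|^2$, which is positive definite for $\Im\zeta>0$. The law of $\Gamma_r$ is invariant under \emph{rotations}, by which we mean conjugation by $O(r)$ or $U(r)$. The upper left corners of $\Gamma_r$ have the laws of $\Gamma_q$, $q\le r$.

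Let $X$ be a matrix with $r$ columns, to which we assign non-zero vectors $d^1,\dots,d^r\in[0,\infty)^K$. The \emph{response} to $X$ is the matrix with entries
\[
\frac{(X^*GX)_{kl}-\delta_{kl}\langle d^k,\Re m\rangle}{\langle d^k,\Im m\rangle^{1/2}\langle d^l,\Im m\rangle^{1/2}} .
\]
To a unit vector supported in block $a$ we assign the indicator of $a$. Convergence of responses refers to finite dimensional distributions in $\zeta$.

\begin{lemma}\label{lem test}
Suppose that $\gamma_N\to\gamma$ in distribution. Let $X$ be independent of $H$ and have independent centred rows with
\[
\E\overline{X_{jk}}X_{jl}=\delta_{kl}\,d^k_{a(j)}/N,\qquad\E|X_{jk}|^4\le C\epsilon/N,
\]
and $\E X_{jk}X_{jl}=0$ if $\beta=2$. Then the response to $X$ converges to $\Gamma_r$ as $N\to\infty$ and then $\epsilon\to0$.
\end{lemma}

\begin{proof}
Condition on $H$. The conditional mean of the response is $\gamma_N(\zeta)+o(1)$ by \eqref{trace}. Let $A$ be the part of $G$ with $|\tau_\alpha|>L$. The entries of $X^*AX$ have conditional variance at most a constant times
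\[
\frac{\|A\|_\hs^2}{N^2}+\frac\epsilon N\sum_j|A_{jj}|^2 .
\]
By \eqref{deloc} its expectation is $O(1/L)+C_L\epsilon$. The remaining part of $X^*GX$ is
\[
Z\sum_{|\tau_\alpha|\le L}\frac{(\sqrt NX^*u_\alpha)(\sqrt NX^*u_\alpha)^*}{\tau_\alpha-\zeta}.
\]
By \eqref{que} the components of the vectors $\sqrt NX^*u_\alpha$ are asymptotically uncorrelated, with variances $\langle d^k,\Im m\rangle/Z$. They are sums of independent terms whose fourth moments add up to $O(\epsilon N\sum_j|u_\alpha(j)|^4)$. This is $O(\epsilon)$ in probability by \eqref{deloc}. Lyapunov's central limit theorem gives the part of \eqref{Gamma} with $|\tau_\alpha|\le L$. Finally let $L\to\infty$.
\end{proof}

\subsection{A random walk on the unitary group}\label{sec walk}
Fix a block $a$ and put $\varphi:=\arg m_a\in(0,\pi)$. Delete indices of this block one at a time in uniformly random order, and let $H_k$ be the matrix after $k$ deletions. By a diagonal argument, every subsequence has a further subsequence along which the functions $\gamma_N$ of $H_k$ converge for every $k\ge0$. Let $\Gamma^{(k)}_r$ be the corresponding matrices \eqref{Gamma}.

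For a matrix $\Gamma$ with positive imaginary part define
\[
R_q(\Gamma):=(\sin\Theta+\cos\Theta\;\Gamma)(\cos\Theta-\sin\Theta\;\Gamma)^{-1},\qquad\Theta:=\diag(\underbrace{\varphi,\dots,\varphi}_q,0,\dots,0).
\]

\begin{lemma}\label{lem step}
For all $k$ and $r$, the functions $\Gamma^{(k)}_r$ and $R_1(\Gamma_r^{(k+1)})$ have the same law.
\end{lemma}

\begin{proof}
Let $X$ have $r-1$ columns and independent Gaussian entries of variance $1/N$. Let $Q$ be the set of the next $q$ indices deleted from $H_k$, and let $e_Q$ be the matrix of the corresponding coordinate vectors. Setting the rows of $X$ in $Q$ to zero changes the responses below by $o(1)$, and we do so. Let $G$ and $G'$ be the resolvents of $H_k$ and $H_{k+q}$. Let $-Y$ consist of the columns of $H_k$ in $Q$, restricted to the complement of $Q$. Then
\begin{gather*}
G_{QQ}=(H_{QQ}-z-Y^*G'Y)^{-1},\qquad e_Q^*GX=G_{QQ}\,Y^*G'X,\\
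X^*GX=X^*G'X+X^*G'Y\,G_{QQ}\,Y^*G'X,
\end{gather*}
and similarly for $X^*Ge_Q$.

Given the deleted indices, $(Y,X)$ is independent of $H_{k+q}$ and satisfies the hypotheses of Lemma \ref{lem test} with $\epsilon=1/N$. The columns of $Y$ have $d=(s_{ab})_b$. So the response of $G'$ to $(Y,X)$ converges to $\Gamma:=\Gamma^{(k+q)}_{q+r-1}$. By \eqref{dyson},
\[
-E-(S\Re m)_a=\frac{\cos\varphi}{|m_a|},\qquad(S\Im m)_a=\frac{\sin\varphi}{|m_a|}.
\]
Write $\Gamma$ in blocks of sizes $q$ and $r-1$, and put $A:=(\cos\varphi-\sin\varphi\,\Gamma_{11})^{-1}$. Since $H_{QQ}\to0$, we get $G_{QQ}\to|m_a|A$. The response of $G$ to $(e_Q,X)$ therefore converges to
\begin{equation}\label{Rq}
\begin{pmatrix}(\sin\varphi+\cos\varphi\,\Gamma_{11})A&A\Gamma_{12}\\\Gamma_{21}A&\Gamma_{22}+\sin\varphi\,\Gamma_{21}A\Gamma_{12}\end{pmatrix}=R_q(\Gamma).
\end{equation}
The law of \eqref{Rq} is invariant under rotations of the first $q$ coordinates. Hence, for an independent unit vector $v$ supported in $Q$, the response to $(v,X)$ has the same limit as the response to $(e_i,X)$, where $i$ is the first index of $Q$. By \eqref{Rq} with $q=1$ this limit is $R_1(\Gamma^{(k+1)}_r)$, whatever the value of $q$.

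Now select each index of block $a$ in $H_k$ independently with probability $1/(\epsilon N)$, and call the selected set $Q$. Given its size, which is tight, $Q$ is uniform. Put $y:=\sqrt\epsilon\sum_{i\in Q}\chi_ie_i$, with independent standard real or complex Gaussians $\chi_i$. By the previous paragraph, the response to $(y/|y|,X)$ converges to $R_1(\Gamma_r^{(k+1)})$ on the event $Q\ne\emptyset$. On the other hand, $(y,X)$ satisfies the hypotheses of Lemma \ref{lem test}. As $\epsilon\to0$ we have $|y|\to1$ in probability, so the same response converges to $\Gamma^{(k)}_r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop sine}]
Let $r\ge2$ and put
\[
U^{(k)}(\zeta):=\bigl(1+\ii\Gamma_r^{(k)}(\zeta)\bigr)\bigl(1-\ii\Gamma_r^{(k)}(\zeta)\bigr)^{-1}.
\]
This function is meromorphic and unitary on the real line, so it is analytic at $\zeta=0$. Let $\nu_k$ be the law of the unitary matrix $U^{(k)}(0)$, which is symmetric if $\beta=1$. It is invariant under rotations. We have
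\[
1\pm\ii R_1(\Gamma)=e^{\pm\ii\Theta}(1\pm\ii\Gamma)(\cos\Theta-\sin\Theta\;\Gamma)^{-1}.
\]
So Lemma \ref{lem step} says that $\nu_k$ is the image of $\nu_{k+1}$ under $U\mapsto e^{\ii\Theta}Ue^{\ii\Theta}$.

By Lemma \ref{lem walk}, $\nu_0$ is a mixture of the uniform measures on the level sets of the determinant. By Lemma \ref{lem det}, $-1$ is almost surely not an eigenvalue of $U^{(0)}(0)$. Thus $\Gamma^{(0)}_r$ has no pole at zero, and no $\tau_\alpha$ vanishes. Letting $r\to\infty$ in Lemma \ref{lem det}, we find that for every $q$ the matrix $\Gamma^{(0)}_q(0)$ has the Cauchy law \eqref{cauchy}.

These laws determine the law of $(\tau_\alpha)$. Indeed, consider $\Gamma_q^{(0)}(0)/q$ as $q\to\infty$. The non-zero eigenvalues of $q^{-1}\sum_{|\tau_\alpha|\le L}\xi_\alpha\xi_\alpha^*/\tau_\alpha$ tend to the numbers $1/\tau_\alpha$ by the law of large numbers. The scalar terms tend to zero in norm. The terms with $|\tau_\alpha|>L$ contribute a matrix whose squared Hilbert--Schmidt norm has conditional mean $O(\sum_{|\tau_\alpha|>L}\tau_\alpha^{-2})$. Hence the ordered positive and negative eigenvalues of $\Gamma_q^{(0)}(0)/q$ converge to those of $\diag(1/\tau_\alpha)$.

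All subsequential limits, for all non-chiral regular pairs, therefore have the same law. GOE and GUE with $K=1$ and $E=0$ are among these models, so this law is $\Sine$.
\end{proof}

\subsection{The chiral case}
Let now $H=\left(\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\right)$ be chiral. Let $Z$ be the sum of the $x_a$ over either side, and let $\sigma_\alpha$ and $v_\alpha$ be the singular values and right singular vectors of $B$. The projection $\Pi_L$ commutes with $\varepsilon$. We apply Theorem \ref{thm que} to $f=P_a-(x_a/Z)P$, where $P$ projects onto the side that contains $a$. This shows that orthonormal vectors $v_\alpha$ in the range of $P\Pi_L$ satisfy
\begin{equation}\label{que2}
\langle v_\alpha,P_av_{\alpha'}\rangle=\delta_{\alpha\alpha'}\,x_a/Z+o(1)\qquad\text{in probability}.
\end{equation}
This holds on both sides, and also after deleting a bounded number of indices.

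\begin{proposition}\label{prop bessel}
The points $\tau_\alpha:=NZ\sigma_\alpha$ converge to $\Bes$.
\end{proposition}

\begin{proof}
Fix a block $b$ of columns, and choose $r$ of its columns uniformly at random. Let $Q$ be their index set, $Y$ the matrix they form, and $B'$ the matrix of the other columns. Choose orthonormal vectors $u_1,\dots,u_r\in\ker B'^*$ as functions of $B'$. By \eqref{deloc}, \eqref{que2} and the central limit theorem,
\begin{equation}\label{null}
\sqrt{NZx_b}\,(u_1,\dots,u_r)^*Y\longrightarrow\mathcal X,
\end{equation}
where $\mathcal X$ is an $r\times r$ standard Gaussian matrix. Here we used $\sum_as_{ab}x_a/Z=1/(Zx_b)$.

Take first $r=1$ and $Q=\{i\}$, and let $\sigma_1$ be the smallest singular value. Then
\[
|v_1(i)|\,|\langle u_1,Y\rangle|=|\langle u_1,Bv_1\rangle|\le\sigma_1 .
\]
So $N|v_1(i)|^2\mathbf 1(\tau_1\le t)$ tends to zero in probability as $N\to\infty$ and then $t\to0$. By \eqref{deloc} it also tends to zero in mean. By \eqref{que2} its mean is $(x_b/Z)\P(\tau_1\le t)+o(1)$. Hence $1/\tau_1$ is tight.

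For general $r$ we may thus assume that $B$ is invertible. Then $u_1,\dots,u_r$ span $\ker B'^*$, and
\[
\bigl((B^*B)^{-1}\bigr)_{QQ}=\Bigl(\sum_{k=1}^rY^*u_ku_k^*Y\Bigr)^{-1}.
\]
With $\omega_\alpha:=\sqrt{NZ/x_b}\,(v_\alpha(i))_{i\in Q}$, this identity and \eqref{null} give
\[
\frac1r\sum_\alpha\frac{\omega_\alpha\omega_\alpha^*}{\tau_\alpha^2}\longrightarrow(r\mathcal X^*\mathcal X)^{-1}.
\]
The terms with $\tau_\alpha>L$ have expected trace $O(1/L)$ by \eqref{deloc}. For $\tau_\alpha,\tau_{\alpha'}\le L$ the quantity $\langle\omega_\alpha,\omega_{\alpha'}\rangle/r$ is a sample mean over $Q$. By \eqref{deloc} and \eqref{que2} it tends to $\delta_{\alpha\alpha'}$ as $N\to\infty$ and then $r\to\infty$. In this double limit the largest eigenvalues of the left side are therefore $\tau_\alpha^{-2}+o(1)$. As $r\to\infty$, the square roots of the eigenvalues of $r\mathcal X^*\mathcal X$ converge to $\Bes$ by definition.
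\end{proof}

\section{Universality at the origin}
Write $H=B+C$, where $B$ and $C$ keep the blocks on which $S_0$ and $S_1$, respectively, are positive. They are independent. The matrix $B$ is a direct sum of independent matrices, one for each set $\{I,I^*\}$. Each summand is regular at $E=0$, of type (ii) if $I=I^*$ and of type (iii) otherwise. By Propositions \ref{prop sine} and \ref{prop bessel}, $B$ is invertible with probability tending to one.

The non-zero blocks of $B^{-1}$ are those with rows in $I$ and columns in $I^*$. Hence the blocks of $B^{-1}(CB^{-1})^k$ are sums over paths with $k$ arrows, and this matrix vanishes for $k>\ell$. With $D:=B^{-1}/N$ and $\widehat C:=-\sqrt N\,C$ we obtain the exact formula
\begin{equation}\label{expansion}
N^{-1-\ell/2}H^{-1}=\sum_{k=0}^\ell N^{(k-\ell)/2}\,D(\widehat CD)^k .
\end{equation}

\subsection{A bound for alternating products}
A path may use a block of $C$ and later its adjoint. Such pairings produce traces, so we use the norm
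\[
\tn{A}:=\|A\|_\hs+\max_a|\Tr P_aA| .
\]

\begin{lemma}\label{lem graph}
Let $\widehat C$ be a Hermitian matrix with independent centred entries that have bounded moments. Suppose that its off-diagonal variances are constant on the blocks of a partition into a bounded number of sets of arbitrary sizes, and that $\E\widehat C_{ij}^2=0$ for $i\ne j$ if $\beta=2$. Then for deterministic matrices $A_0,\dots,A_k$,
\[
\E\|A_0\widehat CA_1\cdots\widehat CA_k\|_\hs^2\lesssim\prod_{j=0}^k\tn{A_j}^2 .
\]
\end{lemma}

\begin{proof}
The case $k=0$ is trivial. Since $\tn{A^*A}\lesssim\|A\|_\hs^2$, it suffices to prove
\[
|\E\Tr(A_1\widehat C\cdots A_n\widehat C)|\lesssim\prod_j\tn{A_j}.
\]
Expand the expectation into cumulants. The factors $\widehat C$ are split into groups of size at least two, and the factors in one group must have the same unordered pair of indices. For a group of size two the cumulant is
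\[
\E\widehat C_{ij}\widehat C_{kl}=\widehat s_{a(i)a(j)}\bigl(\delta_{il}\delta_{jk}+\mathbf 1_{\beta=1}\delta_{ik}\delta_{jl}\bigr)+O(1)\,\mathbf 1(i=j=k=l),
\]
where $\widehat s$ denotes the variances. For larger groups it is bounded. Fix the groups, the orientation of each factor, the choice of term in each group of size two, and the block of every summation index. There are boundedly many such choices.

Each choice gives a sum over a graph whose vertices are the summation indices and whose edges are the matrices $A_j$. Every vertex has degree at least two. Suppose that a vertex meets only one edge. Then this edge is a loop and the vertex has degree two, so it comes from the first term of a group of size two. The cumulant does not depend on this index, and summing over it gives a factor $\Tr P_aA_j$.

Every other vertex meets at least two different edges. Bound the remaining cumulants by constants and sum over these vertices one at a time. At each step the Cauchy--Schwarz inequality replaces each incident factor by its $\ell^2$ norm in the summed index. In the end every remaining edge contributes at most $\|A_j\|_\hs$.
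\end{proof}

\subsection{Proof of Theorem \ref{thm origin}}
Let $\tau$ have law $\Sine$ and let $F$ be an odd integrable function of bounded variation. Integration by parts and the bound on the number variance give
\begin{equation}\label{pv}
\Bigl\|\sum_\alpha F(\tau_\alpha)\Bigr\|_2\lesssim\int\sqrt{\log(2+|t|)}\;|\mathrm dF(t)| .
\end{equation}

\emph{Step 1: The operator $T$.} The sums $\sum_\alpha(\tau^I_\alpha)^{-2}$ are almost surely finite. The block traces of $\bD_L$ vanish unless $I=I^*$, in which case they are $\sum_{|\tau_\alpha^I|\le L}1/\tau^I_\alpha$. By \eqref{pv}, $\tn{\bD_L-\bD_{L'}}\to0$ in probability as $L,L'\to\infty$. Condition on the point processes and apply Lemma \ref{lem graph} to the telescoping sum for $T_L-T_{L'}$. This shows that $T_L$ converges in probability in Hilbert--Schmidt norm.

To see that $T$ has infinite rank, fix $r$. In every $\mathfrak h_I$ choose $r$ basis vectors with $\tau^I_\alpha>0$, with the same choice for $I$ and $I^*$. Let $I_0\to\dots\to I_\ell$ be a longest path. Consider the $r\times r$ minor of $T$ between the chosen vectors of $\mathfrak h_{I_0}$ and $\mathfrak h_{I_\ell^*}$. Condition on everything except the entries of $\bG$ between chosen vectors. The minor is then a polynomial of degree at most $r\ell$ in these entries. Its part of degree $r\ell$ is obtained by setting all other entries of $\bG$ to zero. If we substitute the identity matrix for every $r\times r$ block with $w_{IJ}>0$, this part becomes the determinant of a positive diagonal matrix. So the polynomial is not zero, and the minor almost surely does not vanish.

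\emph{Step 2: Truncation.} For each summand of $B$ let $\tau_\alpha^I$ be its eigenvalues (if $I=I^*$) or singular values (if $I\neq I^*$), multiplied by $NZ_I$. Let $e^I_\alpha$ be the corresponding eigenvectors or singular vectors, supported in the blocks of $I$. Then
\[
De^I_\alpha=\frac{Z_I}{\tau^I_\alpha}\,e^{I^*}_\alpha .
\]
Let $D_L$ be the part of $D$ with $|\tau_\alpha^I|\le L$. We claim that
\begin{equation}\label{trunc}
\tn{D-D_L}\to0\quad\text{in probability as }N\to\infty\text{ and then }L\to\infty .
\end{equation}
For the Hilbert--Schmidt norm this is \eqref{deloc}. The block traces vanish unless $a\in I=I^*$. In that case
\[
\Tr P_a(D-D_L)=\Re g_a\Bigl(\frac{\ii L}{NZ_I}\Bigr)+Z_I\sum_\alpha\langle e^I_\alpha,P_ae^I_\alpha\rangle\,F_L(\tau_\alpha^I),
\]
where $g$ refers to this summand and
\[
F_L(t):=\frac{\mathbf 1(|t|>L)}t-\frac t{t^2+L^2}.
\]
The first term is $O(1/L)$ in $L^2$ by Theorem \ref{thm ll}, because $m$ is purely imaginary on the imaginary axis. The function $F_L$ decays like $|t|^{-3}$. By \eqref{deloc}, \eqref{que} and Proposition \ref{prop sine}, the second term converges in distribution to $x_a\sum_\alpha F_L(\tau_\alpha)$ with $\tau$ of law $\Sine$. This is $O(\sqrt{\log L}/L)$ in $L^2$ by \eqref{pv}, which proves \eqref{trunc}.

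The limiting processes have no point at zero, so $\tn{D_L}$ is tight for each $L$. Therefore $\tn D$ is tight as well. Now apply Lemma \ref{lem graph} conditionally on $B$. The terms with $k<\ell$ in \eqref{expansion} tend to zero. The term with $k=\ell$ differs from $D_L(\widehat CD_L)^\ell$ by a matrix whose Hilbert--Schmidt norm tends to zero in probability, in the order of limits of \eqref{trunc}.

\emph{Step 3: The truncated matrix.} The matrix $D_L(\widehat CD_L)^\ell$ is determined by the points $|\tau^I_\alpha|\le L$ and by the corresponding matrix elements $\langle e^I_\alpha,\widehat Ce^J_{\alpha'}\rangle$. These points converge jointly to independent sine and Bessel processes.

Given $B$, the matrix elements are linear in the independent entries of $\widehat C$. By \eqref{deloc} we have $\sum_i|e^I_\alpha(i)|^4\to0$. This gives Lyapunov's condition and also shows that the diagonal of $\widehat C$ is negligible. By \eqref{que} and \eqref{que2} the matrix elements are asymptotically uncorrelated, up to Hermitian symmetry. Their off-diagonal variances tend to
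\[
\sum_{a\in I,\,b\in J}(S_1)_{ab}\,\frac{x_a}{Z_I}\,\frac{x_b}{Z_J}=\frac{w_{IJ}}{Z_IZ_J},
\]
and for $I=J$ their covariance tends to that of GOE or GUE. So they converge to the entries of $\bZ^{-1/2}\bG\bZ^{-1/2}$, independently of the point processes. Since $\bZ$ commutes with $\bD_L$, the matrix $D_L(\widehat CD_L)^\ell$, written in the basis $(e^I_\alpha)$, converges in distribution to
\[
\bZ\bD_L\bigl(\bZ^{-1/2}\bG\bZ^{-1/2}\,\bZ\bD_L\bigr)^\ell=T_L .
\]

By Weyl's inequality and Steps 1--3, the ordered positive and negative eigenvalues of $N^{-1-\ell/2}H^{-1}$ converge in distribution to those of $T$, uniformly in their index. Taking reciprocals proves the theorem. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
The first claim follows from the convergence of the extreme eigenvalues just proved. If the longest path is unique up to its mirror image, then the non-zero eigenvalues of $T$ are plus and minus the singular values of
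\[
\sqrt c\;D_0X_1D_1\cdots X_\ell D_\ell .
\]
Here the $D_j$ are diagonal matrices of reciprocals of independent $\Bes$ processes, and the $X_j$ are independent standard Gaussian arrays.

Now take a product of $\ell+1$ independent $N\times N$ Ginibre matrices with entries of variance $1/N$. Its inverse, multiplied by $N^{-1-\ell/2}$, has the same singular values as
\[
(N\Sigma_0)^{-1}\sqrt NO_1\,(N\Sigma_1)^{-1}\cdots\sqrt NO_\ell\,(N\Sigma_\ell)^{-1}.
\]
Here the $\Sigma_j$ are the diagonal matrices of singular values of the factors, and the $O_j$ are independent Haar matrices. Finite corners of $\sqrt NO_j$ converge to Gaussian arrays, and $\E\|A\sqrt NO_jA'\|_\hs^2=\|A\|_\hs^2\|A'\|_\hs^2$. The truncation argument above shows that these singular values converge to those of $D_0X_1\cdots X_\ell D_\ell$. For $\beta=2$, Kuijlaars and Zhang \cite{KZ} proved that $N^{\ell+2}$ times the squared singular values of the product converge to the determinantal process with the stated kernel.
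\end{proof}

\appendix
\section{Technical lemmata}
Let $r\ge2$. Let $\mathcal U$ be the set of $r\times r$ unitary matrices, which are required to be symmetric if $\beta=1$. If $\beta=1$, the group $\mathcal G=U(r)$ acts on $\mathcal U$ by $U\mapsto VUV^t$. If $\beta=2$, the group $\mathcal G=U(r)\times U(r)$ acts by $U\mapsto V_1UV_2^*$. Rotations form a subgroup $\mathcal K$, which is $O(r)$ or the diagonal copy of $U(r)$. The normal subgroup $\mathcal G_0=SU(r)$, respectively $SU(r)\times SU(r)$, acts transitively on each level set $\{\det U=e^{\ii\theta}\}$. Let $\nu^\theta$ be the invariant probability measure on this set.

\begin{lemma}\label{lem walk}
Let $\Delta=\diag(e^{\ii\varphi},1,\dots,1)$ with $0<\varphi<\pi$. Let $\nu_0,\nu_1,\dots$ be $\mathcal K$-invariant probability measures on $\mathcal U$ such that $\nu_k$ is the image of $\nu_{k+1}$ under $U\mapsto\Delta U\Delta$. Then $\nu_0$ is a mixture of the measures $\nu^\theta$.
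\end{lemma}

\begin{proof}
The map $U\mapsto\Delta U\Delta$ is the action of an element $d\in\mathcal G$. Let $\mathfrak g_0$ and $\mathfrak k_0$ be the Lie algebras of $\mathcal G_0$ and $\mathcal K\cap\mathcal G_0$. The quotient $\mathfrak g_0/\mathfrak k_0$ consists of the real traceless symmetric matrices if $\beta=1$, and it is $\mathfrak{su}(r)$ if $\beta=2$. It is irreducible under $\mathfrak k_0$, so $\mathfrak k_0$ is a maximal subalgebra. Since $e^{2\ii\varphi}\ne1$, we have $d^{-1}\mathfrak k_0d\ne\mathfrak k_0$. Thus $\mathfrak k_0$ and $d^{-1}\mathfrak k_0d$ generate $\mathfrak g_0$.

Let $\mathcal F\subset C(\mathcal U)$ be a finite dimensional irreducible $\mathcal G$-module on which $\mathcal G_0$ acts non-trivially. As $\mathcal G_0$ is normal, it fixes no non-zero vector of the dual space $\mathcal F^*$. The measures $\nu_k$ define a bounded sequence in $\mathcal F^*$. Give this space an invariant scalar product, and let $\Pi$ be the orthogonal projection onto its $\mathcal K$-invariant vectors. Then $\nu_0=(\Pi d\Pi)^k\nu_k$.

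If $\|\Pi d\Pi\|=1$, then some non-zero vector is fixed by both $\mathcal K$ and $d^{-1}\mathcal Kd$, hence by $\mathcal G_0$. This is impossible, so $\nu_0$ vanishes on $\mathcal F$. By the Peter--Weyl theorem $\nu_0$ is $\mathcal G_0$-invariant.
\end{proof}

\begin{lemma}\label{lem det}
Under $\nu^\theta$, the number $-1$ is almost surely not an eigenvalue of $U$. Let $\Gamma:=\ii(1-U)(1+U)^{-1}$. For fixed $q$ and $r\to\infty$, the upper left $q\times q$ corner $\Gamma_q$ of $\Gamma$ converges in total variation, uniformly in $\theta$, to the Cauchy law
\begin{equation}\label{cauchy}
\mathrm{const}\cdot\det(1+\Gamma_q^2)^{-\beta(q-1)/2-1}\,\mathrm d\Gamma_q .
\end{equation}
\end{lemma}

\begin{proof}
The first claim holds because $\det(1+U)$ is a non-zero real analytic function on a connected orbit.

Under the $\mathcal G$-invariant measure $\int\nu^\theta\,\mathrm d\theta/2\pi$, the matrix $\Gamma$ has the law \eqref{cauchy} with $q=r$; see \cite{For}. Let $v$ be the column that borders $\Gamma_{k-1}$ in $\Gamma_k$, and put $v':=(1+\Gamma_{k-1}^2)^{-1/2}v$. The ratio
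\[
t_k:=\frac{\det(\Gamma_k+\ii)}{\det(\Gamma_{k-1}+\ii)}=\Gamma_{kk}+\ii-v^*(\Gamma_{k-1}+\ii)^{-1}v
\]
has imaginary part $1+|v'|^2$. In the variables $(\Gamma_{k-1},v',\Re t_k)$, the density \eqref{cauchy} of $\Gamma_k$ factorises into the density \eqref{cauchy} of $\Gamma_{k-1}$ and a multiple of $|t_k|^{-\beta(k-1)-2}$. So every corner has the Cauchy law. Moreover, the angles $\vartheta_k:=\arg t_k$ for $q<k\le r$ are independent of each other and of $\Gamma_q$. The density of $\vartheta_k$ on $(0,\pi)$ is proportional to $\sin^{n}\vartheta$, where $n=\beta(k-1)$. For $j\ge1$,
\[
|\E e^{2\ii j\vartheta_k}|=\prod_{l=1}^j\frac{|n/2+1-l|}{n/2+l}\le\frac n{n+2},
\]
and these coefficients are summable in $j$. The product over $k$ of the numbers $n/(n+2)$ tends to zero. So the density of $\sum_{k=q+1}^r\vartheta_k$ modulo $\pi$ converges uniformly to a constant.

Since
\[
\det U=(-1)^r\exp\Bigl(-2\ii\arg\det(\Gamma_q+\ii)-2\ii\sum_{k=q+1}^r\vartheta_k\Bigr),
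\]
the claimed convergence holds uniformly for almost every $\theta$. The law of $\Gamma_q$ under $\nu^\theta$ is weakly continuous in $\theta$, so it holds for every $\theta$.
\end{proof}

\end{document}
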